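\documentclass[aps,prb,onecolumn,nolongbibliography]{revtex4-2}
\usepackage{amsmath,amssymb,braket}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SP}{S^{\infty}_{\mathrm{PCA}}}

\begin{document}

\title{Locating the Anderson transition on random regular graphs with three snapshots per eigenstate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that principal component analysis of wavefunction snapshots detects the Anderson transition on random regular graphs, for box disorder and any connectivity. Three snapshots per eigenstate are enough in the thermodynamic limit, and two are not. Every limit point of the resulting estimate of the critical disorder solves the Abou-Chacra--Anderson--Thouless equation. To obtain this, we show that individual eigenstates of the finite graph are localized all the way to the threshold of the Bethe lattice, that their inverse participation ratio stays bounded away from zero as the threshold is approached, and that it vanishes on the other side. The transition in data space is therefore discontinuous.
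\end{abstract}

\maketitle

\section{Introduction}

Disorder can confine the eigenstates of a quantum system and prevent it from thermalizing~\cite{Anderson}. Random regular graphs (RRGs) are a standard setting for this phenomenon, since they mimic the Hilbert space of an interacting system while being locally identical to the Bethe lattice. They are also known for severe finite-size effects~\cite{Sierant,Rizzo}, so that numerical data alone can hardly tell whether a proposed diagnostic converges to the true critical point.

Vanoni and Vitale~\cite{VV} proposed a diagnostic that needs only projective measurements. One measures the position of the particle $N_r$ times, writes the outcomes in binary, and performs a principal component analysis (PCA). The largest explained variance ratio $\lambda_1$ defines
\begin{equation}
\SP=-\ln\lambda_1 .
\end{equation}
With $N_r$ between $\sqrt{\N}$ and $5\N$, where $\N$ is the number of sites, they extrapolated critical disorders between $17.78\pm0.23$ and $18.53\pm0.26$. The Bethe-lattice value is $W_c\simeq18.17$~\cite{TM,Parisi}. Their analytical argument, however, concerns a different, exponentially long encoding and requires $N_r\gg\N$. Snapshot methods have since been applied to transport~\cite{Bhakuni,Ren} and, numerically and with about a hundred snapshots per state, to many-body ergodicity breaking~\cite{Andreoni}.

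In this work, we prove that $\SP$ with the binary encoding distinguishes the two phases for every $N_r\ge3$. We determine its thermodynamic limit in both phases and show that the two limits are separated by a gap that does not close at the transition. A fixed threshold and three snapshots per eigenstate thus locate the transition.

The proof needs information on individual eigenstates that, to our knowledge, has not been available rigorously. The critical condition goes back to Abou-Chacra, Anderson and Thouless (AAT)~\cite{AAT}, and the jump of the inverse participation ratio was predicted by supersymmetric methods~\cite{Zirnbauer,Efetov,MF}; see Ref.~\cite{Rizzo} for the current picture. On the infinite tree, Aizenman and Warzel~\cite{AW} proved a delocalization criterion complementary to the one for localization, for potentials supported on the whole real line. Aggarwal and Lopatto~\cite{AL} then obtained mobility edges at large connectivity. On finite graphs there are results at weak disorder~\cite{AS,OpenAI}, and at strong disorder or extreme energies~\cite{AM,Geisinger}. The closest work is that of Liu and Lopatto~\cite{LL}, who proved a mobility edge on RRGs of large connectivity with Gaussian disorder. Their observable sums $|\psi(x)|^2$ over an energy window containing of order $\N$ states, and it does not determine the participation ratio of a single state. Our results concern single states, hold in arbitrarily narrow windows, and cover the model simulated in Ref.~\cite{VV}.

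The paper is organized as follows. In Sec.~\ref{sec:sampling} we compute the outcome of the PCA for an arbitrary state. In Sec.~\ref{sec:model} we introduce the model and state the main result, and in Sec.~\ref{sec:concl} we discuss what remains open. The proofs are in the Appendices.

\section{Sampling and analysis of the snapshots}\label{sec:sampling}

Consider a state $\psi$ on $\N=2^L$ sites, with Born probabilities $p_x=|\psi(x)|^2$ and moments $I_q=\sum_xp_x^q$. We draw $N_r$ independent sites from $p$ and store the $L$ binary digits of each one as a row of the data set. If $\mathsf C$ is the covariance matrix of the centered data, then $\lambda_1=\|\mathsf C\|/\tr\mathsf C$. We set $\lambda_1=1$ when all snapshots coincide.

On an RRG the numbering of the sites is random, so the binary encoding acts as a random projection in the spirit of Ref.~\cite{JL}. For a probability vector $p$, define
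\begin{equation}
Q(p)=\mathrm{diag}(p)-pp^T,\qquad \mu(p)=\frac{\|Q(p)\|}{\tr Q(p)},
\end{equation}
with $\mu=1$ for a point mass. Let $\hat p$ be the vector of observed frequencies. In App.~\ref{app:pca} we prove that, for a uniformly random numbering, any state, any $N_r$ and $L\ge7$,
\begin{equation}\label{eq:pca}
\E\,|\lambda_1-\mu(\hat p)|\le2\sqrt{3/L},\qquad
\tfrac12\max_xp_x\le\mu(p)\le2\max_xp_x .
\end{equation}
The sampling error is also independent of $\N$, because $\E\|\hat p-p\|_2^2=(1-I_2)/N_r$.

Now fix $N_r\ge3$. Both $\lambda_1$ and $\mu(\hat p)$ are at least $1/(N_r-1)$, since the matrices have rank at most $N_r-1$. Hence $\E|\SP+\ln\mu(\hat p)|=O(L^{-1/2})$. If all snapshots are distinct, $\mu(\hat p)=1/(N_r-1)$. If two of them coincide, the rank drops and $\mu(\hat p)\ge1/(N_r-2)$. The probability of a coincidence lies between $I_2$ and $\binom{N_r}{2}I_2$, so the PCA behaves as a collision test~\cite{GR}. In particular,
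\begin{equation}\label{eq:three}
\E\,\SP=(1-3I_2+2I_3)\ln2+O(L^{-1/2})\qquad(N_r=3).
\end{equation}
For $N_r\le2$ one has $\lambda_1=1$ for every state, and no information is obtained.

\section{Model and results}\label{sec:model}

We study the Hamiltonian
\begin{equation}
H=-\sum_{\langle x,y\rangle}\big(\ket x\bra y+\ket y\bra x\big)+\sum_x\epsilon_x\ket x\bra x
\end{equation}
on a uniformly random simple graph of degree $K+1\ge3$ with $\N=2^L$ sites. The $\epsilon_x$ are independent and uniform in $[-W/2,W/2]$. The law of $H$ is invariant under renumbering, so Sec.~\ref{sec:sampling} applies.

The pair $(E,W)$ ranges over a compact set $\mathcal P$ on which $W/2>|E|+\sqrt{K+1}$. For $K=2$ and $E=0$ this means $W>2\sqrt3$, far below the transition. Let $J_L$ be any intervals of positive length that shrink to $E$, at any rate. We let the disorder strength at size $L$ be any sequence $W_L\to W$. Eigenstates $\psi_n$ with energies $E_n$ are averaged according to
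\begin{equation}\label{eq:avg}
\langle F\rangle_L=\frac{\E\sum_{E_n\in J_L}F(\psi_n)}{\E\,\#\{n:E_n\in J_L\}},
\end{equation}
where $\E$ includes the graph, the disorder and the measurements. Convergence in law or in probability for eigenstates refers to this ensemble.

The phases are described by the real cavity equation
\begin{equation}\label{eq:cavity}
\Gamma\overset{d}{=}\big(\epsilon-E-\Gamma_1-\dots-\Gamma_K\big)^{-1},
\end{equation}
where the $\Gamma_i$ are independent copies of $\Gamma$. It always has a solution $\nu$ (App.~\ref{app:cavity}). Given $\nu$, let $a_1,a_2,\dots$ be independent copies of $\epsilon-E-\Gamma_1-\dots-\Gamma_{K-1}$, and set
\begin{equation}\label{eq:Lambda}
A(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix},\quad M_n=A(a_n)\cdots A(a_1),\quad b_n=\E\|M_n\|^{-1},\quad \Lambda(\nu)=K\lim_{n\to\infty}b_n^{1/n}.
\end{equation}
Since $b_{n+m}\ge b_nb_m$, the limit exists and
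\begin{equation}\label{eq:fekete}
K^nb_n\le\Lambda(\nu)^n .
\end{equation}
We define $\Lambda(E,W)=\inf_\nu\Lambda(\nu)$, so that uniqueness of $\nu$ need not be assumed. As shown in App.~\ref{app:cavity}, $\Lambda(\nu)$ is $K$ times the growth rate of the AAT kernel at its symmetric point $\beta=1/2$. Thus $\Lambda=1$ is the critical condition solved numerically in Refs.~\cite{TM,Parisi}.

A solution $\nu$ also defines a wavefunction on the infinite tree with root $o$. Attach to each $x\ne o$ a field $\Gamma_x=(\epsilon_x-E-\sum_y\Gamma_y)^{-1}$, where $y$ runs over the children of $x$. The fields of each generation are taken independent with law $\nu$, and independent of the earlier $\epsilon$'s; Eq.~\eqref{eq:cavity} makes this consistent. Let
\begin{equation}\label{eq:phi}
\varphi(o)=1,\qquad\varphi(x)=\prod_{o<y\le x}\Gamma_y,\qquad\Sigma=\sum_{y\sim o}\Gamma_y ,
\end{equation}
with the product taken along the path from $o$ to $x$. Then $H\varphi=E\varphi$ if $\epsilon_o=E+\Sigma$. When $\varphi$ is square summable, we denote by $\Phi$ the vector $\varphi/\|\varphi\|$ conditioned on $|E+\Sigma|\le W/2$.

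\medskip
\noindent\textbf{Theorem.} \emph{There is $\kappa>0$, depending only on $K$ and $\mathcal P$, such that the following holds for $(E,W)\in\mathcal P$ as $L\to\infty$.}

\emph{$(i)$ If $\Lambda(E,W)>1$, then $\langle I_2\rangle_L\to0$. For fixed $N_r\ge3$,}
\begin{equation}\label{eq:deloc}
\lim_{L\to\infty}\langle\SP\rangle_L=\ln(N_r-1).
\end{equation}
\emph{If $N_r\to\infty$ at any rate, $\SP\to\infty$ in probability.}

\emph{$(ii)$ If $\Lambda(E,W)<1$, then $\nu$ is unique and $\varphi$ is almost surely square summable. The Born probabilities of an eigenstate, sorted in decreasing order, converge in law in $\ell^1$ to those of $\Phi$, and $\E I_2(\Phi)\ge\kappa$. For fixed $N_r\ge3$ the following limit exists and satisfies}
\begin{equation}\label{eq:loc}
\lim_{L\to\infty}\langle\SP\rangle_L\le\ln(N_r-1)-\kappa\ln\frac{N_r-1}{N_r-2}.
\end{equation}
\emph{If $N_r\to\infty$ at any rate, $\SP$ converges in law to the finite random variable $-\ln\mu(|\Phi|^2)$.}
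\medskip

The statements on the eigenstates are proved in Apps.~\ref{app:cavity}--\ref{app:jump}. Those on $\SP$ then follow from Sec.~\ref{sec:sampling}. Indeed, at fixed $N_r$ the mean of $-\ln\mu(\hat p)$ is a bounded continuous function of $p\in\ell^1$, and the bounds on the probability of a coincidence give Eqs.~\eqref{eq:deloc} and \eqref{eq:loc}. For $N_r\to\infty$, in case $(i)$ we use $\mu(\hat p)\le2(I_2^{1/2}+\|\hat p-p\|_2)$. In case $(ii)$ we use that $\mu$ is continuous in $\ell^2$ away from point masses, and that $\Phi$ vanishes nowhere.

Because $\kappa$ does not depend on the distance from the transition, the theorem justifies a crossing-point analysis like that of Ref.~\cite{VV}. Take $N_r=3$ and any level $S_*$ with $(1-\kappa)\ln2<S_*<\ln2$. Let $W^*(L)$ be any disorder, with $(E,W^*)\in\mathcal P$, at which $\langle\SP\rangle_L=S_*$. A subsequence of $W^*(L)$ cannot converge to a point with $\Lambda>1$, by Eq.~\eqref{eq:deloc}, or to one with $\Lambda<1$, by Eq.~\eqref{eq:loc}. Therefore
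\begin{equation}\label{eq:crossing}
\Lambda(E,W)=1\quad\text{at every limit point $W$ of }W^*(L).
\end{equation}
If this equation has a single root $W_c$ in the range considered, then $W^*(L)\to W_c$, with no fitting ansatz involved.

The total number of measurements is bounded as well. For $N_r=3$ we have $0\le\SP\le\ln2$. By Hoeffding's inequality, $O(\kappa^{-2}\ln\delta^{-1})$ independent eigenstates from the ensemble \eqref{eq:avg} identify the phase with error probability $\delta$, at any noncritical point and for all sufficiently large $L$.

\section{Conclusions and outlook}\label{sec:concl}

We have proved that the PCA of binary-encoded snapshots detects the Anderson transition on RRGs, reducing the number of snapshots per eigenstate from $\sqrt{\N}$ to the minimal value of three. Along the way we have shown that the AAT condition governs the individual eigenstates of the finite graph, and that their inverse participation ratio jumps between the two phases.

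Some questions are left open. The theorem says nothing at $\Lambda=1$. That $\Lambda(0,W)=1$ has a single root, equal to about $18.17$ for $K=2$, is a numerical finding~\cite{TM,Parisi} which we do not prove. We have not evaluated $\kappa$ or the rate of convergence in $L$, so the exponents fitted in Ref.~\cite{VV} are not addressed. In the delocalized phase we prove that $I_2\to0$, which is weaker than ergodicity.

Finally, Eq.~\eqref{eq:pca} holds for any state, and it applies to spin chains once the configurations are randomly renumbered. Many-body localized states are expected to have exponentially small $I_2$, however, so an analysis with few snapshots would have to exploit the spatial structure of the bit strings.

\appendix

\section{PCA with the binary encoding}\label{app:pca}

Fix the snapshots, not all equal, and let $Q=Q(\hat p)/\tr Q(\hat p)$. This matrix is positive semidefinite, and $\sum_{xy}|Q_{xy}|=2$. Write the label of $x$ as $\sigma_x\in\{\pm1\}^L$, which does not change $\lambda_1$. Then $\mathsf C\propto\sum_{xy}Q_{xy}\sigma_x\sigma_y^T$. Up to a common factor, its nonzero eigenvalues are those of
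\begin{equation}
Q+\Delta,\qquad\Delta=Q^{1/2}\,\Xi\,Q^{1/2},\qquad\Xi_{xy}=(1-\delta_{xy})\,\sigma_x\cdot\sigma_y/L .
\end{equation}
For $x\neq y$ one has $\E\,\Xi_{xy}^2=(\N/L-1)/(\N-1)\le1/L$. For two different pairs, $|\E\,\Xi_{xy}\Xi_{zw}|\le3/(\N-3)$. To see this, average over a label that occurs only once, and use that the $\N$ labels sum to zero. Expanding the traces gives
\begin{equation}
\E\tr\Delta^2,\ \ \E(\tr\Delta)^2\ \le\ \frac2L+\frac{12}{\N-3}\le\frac3L\qquad(L\ge7).
\end{equation}
Since $\lambda_1(1+\tr\Delta)=\|Q+\Delta\|$ and $\lambda_1\le1$, we have $|\lambda_1-\|Q\||\le|\tr\Delta|+\|\Delta\|$. This proves the first part of Eq.~\eqref{eq:pca}.

For the second part, let $p_1=\max_xp_x<1$. Then $p_1(1-p_1)\le\|Q(p)\|\le p_1$ and $1-p_1\le\tr Q(p)\le1-p_1^2$. Hence $p_1/2\le\mu\le\min\{1,p_1/(1-p_1)\}\le2p_1$.

\section{Cavity fields and transfer matrices}\label{app:cavity}

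Below, $c$ and $C$ are positive constants that may change from line to line. In this Appendix and in Apps.~\ref{app:green} and \ref{app:jump} they are uniform over $\mathcal P$ and over the solutions $\nu$.

\subsubsection{Real solutions}

Whatever the law of the $\Gamma_i$, the right side of Eq.~\eqref{eq:cavity} has density at most $1/(W\gamma^2)$ at $\gamma$. Its law depends weakly continuously on $E$, $W$ and the law of the $\Gamma_i$. A solution therefore exists by the Schauder--Tychonoff theorem, and the solutions $(E,W,\nu)$ over $\mathcal P$ form a compact set.

The support of $\nu$ is invariant under $\gamma\mapsto1/(e-K\gamma)$ for all small $e$, because $|E|<W/2$. For suitable $e$ this map is conjugate to an irrational rotation, so the support is all of $\mathbb R$. For $1\le k\le K+1$, the density of $\epsilon-E-\Gamma_1-\dots-\Gamma_k$ is
\begin{equation}
g_k(a)=W^{-1}\,\Prob\big(|a+E+\Gamma_1+\dots+\Gamma_k|\le W/2\big).
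\end{equation}
It is positive and jointly continuous in $(a,E,W,\nu)$. By compactness, $g_k\ge c$ on every bounded interval.

The density of $\Gamma$ is $\gamma^{-2}g_K(1/\gamma)$, which is comparable to $\gamma^{-2}$ for $|\gamma|\ge1$. Convolving with $g_{K-1}$ gives $g_K(a)\ge c/(1+a^2)$. Conversely, for large $|a|$ the event defining $g_K(a)$ forces some $|\Gamma_i|\ge|a|/2K$, with $\Gamma_i$ in an interval of length $W$ fixed by the other fields. Thus $g_K(a)\le C/(1+a^2)$. The direction $\theta\in[0,\pi)$ of the vector $(\Gamma,1)$ has density $q=(1+\gamma^{-2})g_K(1/\gamma)$, where $\gamma=\cot\theta$. We conclude that
\begin{equation}\label{eq:q}
c\le q(\theta)\le C .
\end{equation}

\subsubsection{The wavefunction along a path}

Along a path $o=x_0,x_1,\dots,x_{n+1}$, let $u_j=(\varphi(x_{j+1}),\varphi(x_j))^T$. Let $a_j$ be $\epsilon_{x_j}-E$ minus the fields of the children of $x_j$ off the path. Then $u_j=A(a_j)u_{j-1}$. The direction of $u_n$ is independent of $a_1,\dots,a_n$ and of the side branches, and it has density $q$. This gives two descriptions of the path.

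\emph{Backward.} After exchanging the two components, $u_n,u_{n-1},\dots,u_0$ is generated by independent matrices $A(a)$, from an independent initial direction whose density obeys Eq.~\eqref{eq:q}.

\emph{Forward.} Let $e_\theta=(\cos\theta,\sin\theta)^T$. A matrix $M$ with unit determinant acts on directions with Jacobian $|Me_\theta|^{-2}$. Hence, given the $a_j$ and the side branches, the direction of $u_0$ has a density between
\begin{equation}\label{eq:forward}
c\,|M_ne_\theta|^{-2}\quad\text{and}\quad C\,|M_ne_\theta|^{-2}.
\end{equation}

\subsubsection{Fractional moments of a chain}

Let $0<s<1$ and $c_s=\sup_{z\in\mathbb C}\E|\epsilon-z|^{-s}<\infty$. Let $D_{[i,k]}$ be the determinant of the chain with diagonal $a_i,\dots,a_k$ and hopping $-1$. Its end-to-end Green's function is $1/D_{[i,k]}$. Put $m_{[i,k]}=\E|D_{[i,k]}|^{-s}$, equal to $1$ for an empty chain. The determinant is affine in $a_j$ with slope $D_{[i,j-1]}D_{[j+1,k]}$, so
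\begin{equation}\label{eq:cut}
m_{[i,k]}\le c_s\,m_{[i,j-1]}\,m_{[j+1,k]}\qquad(i\le j\le k).
\end{equation}
This only requires that the $a_j$ be independent, each equal to a copy of $\epsilon$ plus an independent shift.

For the $a_j$ of Eq.~\eqref{eq:Lambda}, write $m_n(s)=m_{[1,n]}$. For real $X,Y$ we have $\E|Xa+Y|^{-s}\le C_s(X^2+Y^2)^{-s/2}$. This is elementary with $\epsilon$ in place of $a$, and a shift by $d$ costs a factor $(1+|d|)^s$, which has finite mean. Now $D_{[1,n]}=(a_n,-1)M'(a_1,1)^T$, with $M'=A(a_{n-1})\cdots A(a_2)$. Apply the inequality to $a_n$, and then to $a_1$ using the longer row of $M'$. With Jensen's inequality, this gives
\begin{equation}\label{eq:mb}
m_n(s)\le C_s\,\E\|M_{n-2}\|^{-s}\le C_s\,b_{n-2}^{\,s}.
\end{equation}

The moment $\E|\varphi(x_n)|^s=\E\prod_j|\Gamma_{x_j}|^s$ is obtained by iterating $n$ times the AAT kernel with $\beta=s/2$. It is at most $c_sm_{n-1}(s)\le C_sb_{n-3}^s$. It is at least $c\,b_n$, because $1\le\|M_n\|\,|\varphi(x_n)|\,(1+\Gamma_{x_{n+1}}^2)^{1/2}$. Its growth rate therefore tends to $\Lambda(\nu)/K$ as $s\to1$, as stated in Sec.~\ref{sec:model}.

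\section{From eigenstates to Green's functions}\label{app:green}

We use repeatedly that the expected number of cycles of any fixed length in an RRG is bounded~\cite{Bollobas}. In particular, a ball of fixed radius around a given site $o$ is a tree with probability tending to one.

\subsubsection{Spectral averaging}

We need the following form of spectral averaging~\cite{SW}. At a real energy $E'$, let $G=(H-E')^{-1}$, $\varphi_L=G(\cdot,o)/G(o,o)$ and $\Sigma_L=\sum_{y\sim o}\varphi_L(y)$. Away from $o$, one has $\varphi_L=(H^{(o)}-E')^{-1}\sum_{y\sim o}\ket y$, where $H^{(o)}$ is $H$ with $o$ removed. So $\varphi_L$ does not depend on $\epsilon_o$.

Almost surely the spectrum is simple, and the eigenvalues with $\psi_n(o)\ne0$ are the solutions of $\epsilon_o=E'+\Sigma_L(E')$. The derivative of the right side is $\|\varphi_L\|^2=|\psi_n(o)|^{-2}$. Changing variable from $\epsilon_o$ to $E'$ gives, for bounded $F$,
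\begin{equation}\label{eq:SA}
\E\sum_{E_n\in J_L}|\psi_n(o)|^2F(\psi_n)=\frac1{W_L}\int_{J_L}dE'\;\E\Big[\mathbf 1\{|E'+\Sigma_L|\le W_L/2\}\,F\big(\varphi_L/\|\varphi_L\|\big)\Big].
\end{equation}
If $F$ is invariant under renumbering, the left side equals $\N^{-1}\E\sum_{E_n\in J_L}F(\psi_n)$. It is therefore enough to study $\varphi_L$ along arbitrary sequences $E'=E_L\to E$.

\subsubsection{Number of levels}

Adapting Wegner's argument~\cite{Wegner}, we show that for large $L$
\begin{equation}\label{eq:count}
\E\,\#\{n:E_n\in J_L\}\ge c\,\N|J_L| .
\end{equation}
Choose $\delta>0$ such that $W_L/2-\delta>|E'|+\sqrt{K+1}$ on $J_L$. Let $I$ consist of a site lying on no triangle and its $K+1$ neighbors. The adjacency matrix of $I$ has norm $\sqrt{K+1}$. For $y\in I$, set $\epsilon_y=-W_L/2+\xi_y+t$, with $\xi_y\in[0,\delta]$ and $t\in[0,W_L-\delta]$.

As $t$ sweeps its range, the block $H_I-E'$ passes from negative to positive definite and loses $K+2$ negative eigenvalues. Only $K+1$ sites of $I$ couple to the outside, so the initial and final Schur complements differ by a matrix of rank at most $K+1$. By additivity of inertia, at least one level crosses each $E'\in J_L$. The Hellmann--Feynman theorem then gives
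\begin{equation}
\int dt\sum_{E_n\in J_L}\sum_{y\in I}|\psi_n(y)|^2\ge|J_L| .
\end{equation}
We integrate over $\xi$, noting that each configuration $(\epsilon_y)_{y\in I}$ arises for a set of $t$ of length at most $\delta$. The disorder average of the double sum is thus at least $\delta^{K+1}W_L^{-K-2}|J_L|$. Summing over the center of $I$ proves Eq.~\eqref{eq:count}.

\section{The delocalized phase}\label{app:deloc}

\subsubsection{Square summability requires $\Lambda(\nu)\le1$}

The mechanism is the proliferation of resonances identified in Ref.~\cite{AW}. Here a first-moment argument is enough. Suppose that $\varphi$ is almost surely square summable, and write $\Lambda=\Lambda(\nu)$.

Along a path as above, let $\mathcal A_j$ be the event that the side branches at $x_j$ carry total weight $\sum\varphi^2\le Y_*\,\varphi(x_j)^2$. This event depends only on those branches, it implies a bound on $|a_j|$, and its probability tends to one as $Y_*\to\infty$. Given $\Lambda'<\Lambda$, we can therefore choose $\ell$ and then $Y_*$ so that $\Prob(\mathcal A_0)>0$ and
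\begin{equation}\label{eq:block}
\E\big[\|M_\ell\|^{-1};\ \mathcal A_1\cap\dots\cap\mathcal A_\ell\big]\ge(\Lambda'/K)^\ell .
\end{equation}

Let $n$ be a multiple of $\ell$, and $\mathcal A=\mathcal A_0\cap\dots\cap\mathcal A_n$. The sum of $|u_n|^2$ over all $(K+1)K^n$ paths is at most $K$ times the weight of $\varphi$ in the ball of radius $n+1$. For a path on which $\mathcal A$ holds, that weight is at most $Cn\max_j|u_j|^2$. Using Eq.~\eqref{eq:forward},
\begin{equation}\label{eq:sumrule}
Cn\ \ge\ K^n\,\E\Big[\frac{|u_n|^2}{\max_j|u_j|^2};\mathcal A\Big]\ \ge\ cK^n\,\E\Big[\int_0^\pi\frac{d\theta}{\max_j|M_je_\theta|^2};\mathcal A\Big].
\end{equation}

Split $M_n$ into $n/\ell$ consecutive blocks, and let $\Pi$ be the product of their norms. Recall that $\|M^{-1}\|=\|M\|\ge1$ for $2\times2$ matrices with unit determinant. If $\theta$ is within $\|M_n\|^{-1}$ of the direction most contracted by $M_n$, then on $\mathcal A$
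\begin{equation}
|M_je_\theta|\le\frac{\|M_j\|+\|M_nM_j^{-1}\|}{\|M_n\|}\le\frac{C\,\Pi}{\|M_n\|}.
\end{equation}
The integral in Eq.~\eqref{eq:sumrule} is thus at least $c\|M_n\|/\Pi^2$. By the Cauchy--Schwarz inequality, independence of the blocks, and Eqs.~\eqref{eq:fekete} and \eqref{eq:block},
\begin{equation}
Cn\ \ge\ K^n\,\frac{\E[\Pi^{-1};\mathcal A]^2}{b_n}\ \ge\ c\,\Big(\frac{\Lambda'^2}{\Lambda}\Big)^n .
\end{equation}
Hence $\Lambda'^2\le\Lambda$ for all $\Lambda'<\Lambda$, that is, $\Lambda\le1$.

\subsubsection{Vanishing of the inverse participation ratio}

Assume $\Lambda(E,W)>1$. On the infinite tree in which every site has $K$ children, let $\Gamma(\eta)$ be the root Green's function at $E+i\eta$, and let $Y(\eta)=\|(H-E-i\eta)^{-1}\ket o\|^2$. As $\eta\downarrow0$, $Y(\eta)$ increases to a limit $Y$. In terms of the subtrees of the children,
\begin{equation}
Y(\eta)=|\Gamma(\eta)|^2\Big(1+\sum_{i=1}^KY_i(\eta)\Big).
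\end{equation}
If $Y<\infty$ while some $Y_i=\infty$, then $\Gamma(\eta)\to0$ and so $\sum_i|\Gamma_i(\eta)|\to\infty$. This has probability zero by Fatou's lemma, since $\E|\Gamma_i(\eta)|^s\le c_s$. Therefore $\Prob(Y<\infty)\le\Prob(Y<\infty)^K$, and this probability is $0$ or $1$.

If it were $1$, the spectral theorem would give real limits $\Gamma(0^+)$ solving Eq.~\eqref{eq:cavity}, with square summable $\varphi$. This is excluded by the previous subsection. Thus $Y=\infty$ almost surely.

On the finite graph, for every $\eta>0$,
\begin{equation}
\|\varphi_L\|^2\ge\Big\|(H^{(o)}-E_L-i\eta)^{-1}\sum_{y\sim o}\ket y\Big\|^2 .
\end{equation}
At fixed $\eta$ the resolvent is uniformly approximated by polynomials, so the right side converges in law to a sum of $K+1$ copies of $Y(\eta)$. Letting $\eta\downarrow0$ shows that $\|\varphi_L\|\to\infty$ in probability. Eq.~\eqref{eq:SA} with $F=|\psi(o)|^2$ gives $\E\sum_{E_n\in J_L}I_2(\psi_n)=o(\N|J_L|)$. Together with Eq.~\eqref{eq:count}, this proves $\langle I_2\rangle_L\to0$.

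\section{The localized phase}\label{app:loc}

We use the fractional moment method~\cite{AM,ASFH}, with resampling of the potential as in Ref.~\cite{AENSS}. The finite-volume criteria of Ref.~\cite{ASFH} lose powers of the surface of a ball, which is exponentially large on a tree. We avoid this loss by resampling only a thin tube around each path, and by building the approximate Green's function from a slightly perturbed potential.

The one external input is the two-site bound of Refs.~\cite{AM,ASFH}. If the diagonal entries at $z$ and $w$ (possibly equal) of a real symmetric matrix are independent and uniform on intervals of length $d$, and all other entries are fixed, then its inverse $G$ obeys
\begin{equation}\label{eq:apriori}
\E|G(z,w)|^s\le C_s\,d^{-s}\qquad(0<s<1).
\end{equation}

Fix $\nu$ with $\Lambda(\nu)<1$. By Eqs.~\eqref{eq:fekete} and \eqref{eq:mb}, $K^nm_n(s')\to0$ for some $s'<1$. We can thus choose $\ell$, and then $s<s'$, so that
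\begin{equation}
\zeta:=\big[2c_{s'}m_\ell(s')\big]^{1/(\ell+1)}<1/K,\qquad\tau:=K\zeta^{s/s'}<1 .
\end{equation}
We put $\alpha=s(1-s/s')>0$, $\epsilon_y=W_Lv_y$ and $G=(H-E_L)^{-1}$. The graph is held fixed in the first two subsections.

\subsubsection{Local approximation}

Let $x$ be a site whose ball $B_{R+1}$ of radius $R+1$ induces a tree, and let $|y|$ be the distance from $x$. Divide $[-1/2,1/2]$ into cells of length $h$. For each $y\in B_{R+1}$, draw $v_y'$ uniformly in the cell containing $v_y$. Then $v'$ has the same law as $v$, and given $v'$ each $v_y$ is still uniform in a cell.

Draw independent fields $\Gamma_z$ with law $\nu$ at the sites $|z|=R+1$. Run the cavity recursion inward with potential $Wv'$ and energy $E$. With $\varphi$ and $\Sigma$ as in Eq.~\eqref{eq:phi}, rooted at $x$, define $P=\varphi/(Wv'_x-E-\Sigma)$ on $B_R$ and $P=0$ elsewhere. The value $P(y)$ is the end-to-end Green's function of the path from $x$ to $y$, with the side branches absorbed in the diagonal. Applying Eq.~\eqref{eq:cut} at both ends and at every $(\ell+1)$-th site gives
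\begin{equation}\label{eq:Pdecay}
\E|P(y)|^{s'}\le C\zeta^{|y|}.
\end{equation}
The same bound holds for $\Gamma_zP(y)$ when $|y|=R$ and $z$ is a child of $y$, by averaging first over $v_y'$.

Computing $(H-E_L)P$ and applying $G$, we obtain
\begin{equation}\label{eq:param}
G(x,t)=P(t)-\sum_{|y|\le R}\xi_yP(y)G(y,t)-\sum_{\substack{y\sim z\\|y|=R,\ |z|=R+1}}P(y)\big[\Gamma_zG(y,t)-G(z,t)\big].
\end{equation}
Here $\xi_y=W_Lv_y-E_L-Wv'_y+E$, so $|\xi_y|\le2Wh$ for large $L$.

For $U\subset B_{R+1}$, let $\E_U$ be the average over $(v,v')$ on $U$, with everything else frozen. Take $z,w\in U$, and let $g$ be the mean of $|G(z,w)|^s$ under $\E_U$ given $v'$. By Eq.~\eqref{eq:apriori}, $g\le Ch^{-s}$ and $\E_Ug\le C$. Given the frozen variables, $P$ depends only on $v'$. H\"older's inequality therefore yields
\begin{equation}\label{eq:holder}
\E_U|P(y)G(z,w)|^s\le C\,h^{\alpha-s}\,\big(\E_U|P(y)|^{s'}\big)^{s/s'} .
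\end{equation}
We take $U=B_{R+1}$, average over the $\Gamma_z$ with Jensen's inequality, and use Eq.~\eqref{eq:Pdecay}. Since $|\cdot|^s$ is subadditive, Eq.~\eqref{eq:param} gives
\begin{equation}\label{eq:local}
\E|G(x,t)-P(t)|^s\le C\big(h^\alpha+h^{-s}\tau^R\big),\qquad t\in B_R .
\end{equation}
The right side is made arbitrarily small by choosing first $h$ and then $R$.

This derivation used only the rows of $H$ indexed by $B_R$ and the randomness of the diagonal on $B_{R+1}$. It holds equally when $x$ has $K$ children, in which case $P(x)$ has law $\nu$, and when the rest of the matrix is arbitrary. Consequently, \emph{the root field of a branch whose first $\rho$ generations are random converges in law to $\nu$ as $\rho\to\infty$, uniformly in the frozen data beyond them.} Taking these data from any other solution of Eq.~\eqref{eq:cavity} shows that $\nu$ is unique.

\subsubsection{Decoupling}

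For $y\in B_R$, let the tube $U_y$ consist of the sites of $B_{R+1}$ within distance $\rho$ of the path from $x$ to $y$. Under $\E_{U_y}$ the side branches of the path are independent. Those attached to interior sites of the path, at distance at most $R-\rho$ from $x$, have $\rho$ random generations. The laws of their fields are therefore uniformly close to $\nu$.

For a chain of $\ell$ sites, the average of $|D|^{-s'}$ over its own potentials is a bounded continuous function of the side fields. Boundedness follows from Eq.~\eqref{eq:cut}. The same bound with a larger exponent gives uniform integrability, and hence continuity. We can thus fix $\rho$ so that every block of $\ell$ such sites has moment at most $2m_\ell(s')$. Cutting the path with Eq.~\eqref{eq:cut}, at a bounded cost for the remaining sites, gives
\begin{equation}\label{eq:tube}
\E_{U_y}|P(y)|^{s'}\le C\zeta^{|y|},\qquad|U_y|\le C(|y|+1).
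\end{equation}
The constants do not depend on $h$, $R$ or the frozen variables.

Let $\hat G$ be the Green's function with $v$ replaced on $U_y$ by an independent copy. For $z\in U_y$, the resolvent identity gives
\begin{equation}
|G(z,t)|^s\le|\hat G(z,t)|^s+C\sum_{w\in U_y}|G(z,w)|^s|\hat G(w,t)|^s .
\end{equation}
The matrix $\hat G$ has the law of $G$, is independent of the auxiliary fields at distance $R+1$, and is unaffected by $\E_{U_y}$. We insert this inequality in each term of Eq.~\eqref{eq:param}, apply $\E_{U_y}$ using Eqs.~\eqref{eq:holder} and \eqref{eq:tube}, and then average over the rest. For $f(x,t)=\E|G(x,t)|^s$ and any site $t$, the result is
\begin{equation}\label{eq:contract}
f(x,t)\le\E|P(t)|^s+\sum_{w\in B_{R+1}}k(|w|)\,f(w,t),\qquad
\sum_{w\in B_{R+1}}k(|w|)\le C\Big(h^\alpha\sum_{n\ge0}(n+1)\tau^n+h^{-s}R\,\tau^R\Big).
\end{equation}
The coefficients $k\ge0$ depend only on the distance, by the symmetry of the ball. We fix $h$ and then $R$ so that their sum is at most $1/2$.

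\subsubsection{Convergence of the eigenstates}

Let $\mathcal D$ be the set of sites whose ball of radius $R+1$ does not induce a tree. Each of them is close to a short cycle, so $\E|\mathcal D|\le C$. Let $T_j$ be $\N^{-1}$ times the sum of $f(x,t)$ over the pairs for which $x$ is at distance at least $j(R+1)$ from $\mathcal D\cup\{t\}$.

Spheres in a regular graph are no larger than in the tree. The coefficients in Eq.~\eqref{eq:contract} therefore sum to at most $1/2$ also over $x$, at fixed $w$. For $x\in\mathcal D$ we use $f\le C$ from Eq.~\eqref{eq:apriori}, and by Eq.~\eqref{eq:Pdecay} we have $\sum_t\E|P(t)|^s\le C$. Summing Eq.~\eqref{eq:contract} gives
\begin{equation}
T_0\le C+\tfrac12T_0+C|\mathcal D|,\qquad T_j\le\tfrac12T_{j-1}\quad(j\ge1).
\end{equation}
Averaging over the graph, $\E\,T_j\le C2^{-j}$ uniformly for large $L$.

For fixed $j$, the site $o$ is at distance at least $j(R+1)$ from $\mathcal D$ with probability tending to one. Since $\sum|G|^2\le(\sum|G|^s)^{2/s}$, the $\ell^2$ norm of $G(o,\cdot)$ outside a large ball is small in probability, uniformly for large $L$. Inside any fixed ball, Eq.~\eqref{eq:local} shows that $G(o,\cdot)$ converges in law to $\varphi/(\epsilon_o-E-\Sigma)$. This vector is square summable by Eq.~\eqref{eq:Pdecay}.

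Dividing by $G(o,o)$, we find that $\Sigma_L$ and the sorted entries of $|\varphi_L|^2/\|\varphi_L\|^2$ converge jointly in law to their counterparts on the tree. The variable $\Sigma$ has no atoms, and $\Prob(|E+\Sigma|\le W/2)=Wg_{K+1}(0)>0$. Eq.~\eqref{eq:SA} now gives the convergence stated in part $(ii)$.

\section{The jump at the transition}\label{app:jump}

It remains to bound $\E I_2(\Phi)$ from below, uniformly over the points of $\mathcal P$ with $\Lambda<1$. We truncate the paths at a barrier, as is customary for branching random walks~\cite{Shi}.

\subsubsection{A renewal bound}

Let $w_j=M_je_\theta$, with $\theta$ uniform and independent of the $a_j$. For $r>0$ and $t\ge1$ we claim that
\begin{equation}\label{eq:Z}
Z(r,t):=\sum_{n\ge0}K^n\,\Prob\Big(|w_n|\ge r,\ \max_{j\le n}|w_j|\le tr\Big)\le C_t\,r ,
\end{equation}
where $C_t$ stays bounded as $\Lambda\uparrow1$.

We first show that four steps can reset the direction. Start from any vector $w$. Take $1\le|a_1|\le2$ and $32t\le|a_2|\le32t+1$, with signs such that no cancellation occurs in the first component. After these two steps the norm is at least $32t|w|$, and the ratio $z$ of the first to the second component obeys $|z|\ge1$. Next take $|a_3|,|a_4|\le3$, each of which changes the norm by a factor at most $4$. Since $g_{K-1}$ is bounded below on bounded intervals, $z'=a_3-1/z$ has density at least $c$ on $[-2,2]$. Then $z''=a_4-1/z'$ has density at least $c/(1+z''^2)$, which is a multiple of the uniform law on directions. After a random rejection, we obtain an event of probability $c_t$ on which the final direction is exactly uniform and the norm has grown by a factor in $[2t,C_t]$. We call it a reset.

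Consider trajectories made of $k$ consecutive blocks. Each block is a stretch obeying the conditions in Eq.~\eqref{eq:Z}, relative to its initial norm, followed by a reset. We give weight $K^n$ to a trajectory of $n$ steps. The total weight, summed over the block lengths, is then at least $(c_tZ)^k$.

Within a block, the relative norm first exceeds $tr$ during the four steps of the reset. Given the start of a block there are thus at most four choices for its end, and each trajectory is counted at most $4^k$ times. Its final norm is at most $X=(C_ttr)^k$. For uniform $\theta$, $\Prob(|Me_\theta|\le X)\le X/\|M\|$. By Eq.~\eqref{eq:fekete},
\begin{equation}
(c_tZ)^k\le4^kX\sum_{n\ge0}K^nb_n\le\frac{(4C_ttr)^k}{1-\Lambda}.
\end{equation}
Taking the $k$-th root and letting $k\to\infty$ removes the factor $(1-\Lambda)^{-1}$ and proves Eq.~\eqref{eq:Z}.

\subsubsection{Uniform bound on the norm}

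Consider the branch through a neighbor $x_1$ of $o$. By Eq.~\eqref{eq:forward}, the expected number of paths in it that end when $|u_n|$ first exceeds $t|u_0|$ is at most
\begin{equation}
C\sum_nK^n\,\E\Big[|w_n|^{-2};\ |w_n|=\max_{j\le n}|w_j|>t\Big]\le C\sum_{i\ge0}\frac{Z(2^it,2)}{(2^it)^2}\le\frac Ct .
\end{equation}
For the paths that stay below this barrier we use the backward description:
\begin{align}
\sum_nK^n\,\E\Big[\frac{|u_n|^2}{|u_0|^2};\ \max_{j\le n}|u_j|\le t|u_0|\Big]
&\le C\sum_nK^n\,\E\Big[|w_n|^{-2};\ \max_{j\le n}|w_j|\le t|w_n|\Big]\nonumber\\
&\le C\sum_{i\ge0}\frac{Z(2^i/t,2t)}{(2^i/t)^2}\le C_t .
\end{align}
By Markov's inequality, the weight $\sum\varphi^2$ of the branch exceeds $X|u_0|^2$ with probability at most $C/t+C_t/X$. Moreover, $|u_0|^2=1+\Gamma_{x_1}^2$ has uniformly bounded tails. Hence $\Prob(\|\varphi\|>X)\to0$ as $X\to\infty$, uniformly over the localized part of $\mathcal P$.

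The event conditioned on in the definition of $\Phi$ has probability $Wg_{K+1}(0)\ge c$. There is thus a uniform $X_0$ such that $\|\varphi\|\le X_0$ with conditional probability at least $1/2$. Since $I_2(\Phi)\ge|\Phi(o)|^4=\|\varphi\|^{-4}$, we may take $\kappa=1/(2X_0^4)$. This completes the proof of the theorem.

\end{document}
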